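\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Def}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}

\title[Elliptic equations without entire solutions]{Uniformly elliptic equations without nonconstant entire solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct uniformly elliptic equations $\nabla\cdot(\gamma\nabla u)=0$ on $\R^n$, $n\geq3$, such that: (i) $\gamma$ is H\"older continuous of every order less than one, and every entire solution is constant, with no growth condition imposed; or (ii) $\gamma$ is smooth with bounded derivatives of all orders, and every nonconstant entire solution grows doubly exponentially along a sequence of radii. The regularity in (i) is optimal up to a power of a logarithm and the rate in (ii) is optimal. In particular, nonconstant solutions of polynomial growth need not exist. This remains true for smooth scalar coefficients.

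The argument is by duality. The potential of a localized source is steered to an exact dipole, and the dipole is absorbed in a shell whose ellipticity and regularity do not depend on the source. Every entire solution is then orthogonal to that source. A dense family of sources is treated one after the other.
\end{abstract}

\maketitle

\section{Introduction}

Much is known about how few entire solutions a uniformly elliptic equation $\nabla\cdot(\gamma\nabla u)=0$ has; see, e.g., \cite{CM97,CM98,Li,LW,Moser}. A solution that grows more slowly than a small power of $|x|$ is constant \cite{Moser}. The solutions of growth $O(|x|^d)$, $d\geq1$, form a space of dimension at most $Cd^{n-1}$ \cite{CM98,Li}, and the size of $C$ is studied in \cite{LW}. These results hold for bounded measurable coefficients, and they are all upper bounds. They leave two existence questions open. Must there be a nonconstant entire solution of polynomial growth? Must there be a nonconstant entire solution at all?

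Positive answers are available under additional structure. Solutions of polynomial growth are obtained from quasiconformal maps in the plane \cite{AIM}, and from correctors when the coefficients are periodic or stationary random; see, e.g., \cite{AL,FO,MSt}. If growth is not restricted, existence follows from unique continuation through the Runge approximation of Lax and Malgrange \cite{Lax,Mal}. Unique continuation holds for Lipschitz coefficients \cite{AKS,GL} and for log-Lipschitz coefficients \cite{Jez}. It fails for H\"older coefficients in dimension $n\geq3$ \cite{Man,Miller,Plis}. These counterexamples exhibit one solution that vanishes on an open set. They obstruct the Runge argument but do not exclude entire solutions. To our knowledge, neither question has been answered for general coefficients.

We answer both questions negatively in every dimension $n\geq3$. For each modulus of continuity that violates the Osgood condition, we find a coefficient with that modulus whose only entire solutions are the constants. We also find a smooth coefficient with bounded derivatives for which no nonconstant solution grows more slowly than $\exp(e^{c|x|})$. Conversely, we prove that every equation with uniformly Lipschitz coefficients has infinitely many independent solutions of at most doubly exponential growth.

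One ingredient is the passage from a Fourier mode on a cylinder to a mode that decays faster. This mechanism is due to Pli\'s \cite{Plis} and Miller \cite{Miller}. Mandache \cite{Man} carried it to non-Osgood moduli, and Krymskii, Logunov and Pagano \cite{KLP} used it to obtain doubly exponential decay with uniformly $C^1$ coefficients. We give a self-contained version adapted to our needs. Filonov \cite{Fil} transplanted such a construction to $\R^3$ to produce a compactly supported eigenfunction. Rough coefficients have also been used to hide information in Calder\'on's problem \cite{DKN,OAI}. The new point here is that an arbitrary source of zero mean can be led into one fixed device, so that infinitely many sources can be treated with uniform bounds on the coefficient.

Section \ref{sec:method} outlines the method and Section \ref{sec:main} states the results. In Section \ref{sec:optimal}, we explain why a simpler construction cannot work and prove that the doubly exponential rate is optimal. The constructions are carried out in Section \ref{sec:proofs}. Section \ref{sec:ext} treats scalar coefficients and Riemannian metrics.

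\section{Statement of the Problem and Outline of the Method}\label{sec:method}

Write $L_\gamma u=\nabla\cdot(\gamma\nabla u)$. We look for a symmetric, uniformly elliptic matrix field $\gamma$ such that $L_\gamma u=0$ in $\R^n$ forces $u$ to be constant, or at least to be very large.

Call \emph{source} a function $\varphi\in C_0^\infty(\R^n)$ with $\int\varphi=0$. Suppose that there are a compactly supported $w\in H^1(\R^n)$ and a bounded $f$ with
\[
L_\gamma w=\varphi+f\quad\textnormal{in }\R^n .
\]
Let $u$ be an entire solution and let $\chi$ be a cutoff equal to one near the support of $w$. Testing the equation of $w$ with $\chi u$, and the equation of $u$ with $w$, gives
\begin{equation}\label{eq:dual}
\int u\varphi=-\int uf .
\end{equation}
If $f=0$, every entire solution is orthogonal to $\varphi$. If $f$ is very small, a solution that is not orthogonal to $\varphi$ must be very large on the support of $f$. A function orthogonal to all sources is constant. It is therefore enough to produce such a $w$ for each member of a dense sequence of sources.

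We build $\gamma$ from the inside out. At a given stage, $\gamma$ is the identity outside a ball, and we consider the potential of the next source. A small perturbation of $\gamma$ outside the ball makes this potential an exact dipole far away. We then add a rescaled copy of a fixed shell that brings the dipole to zero. The functions $w$ of the previous stages are supported inside the ball and are not affected.

\section{Notation, Hypotheses and Main Results}\label{sec:main}

\subsection{Notation}
We write $B(x,r)$ for an open ball and $B_r=B(0,r)$. For $\Lambda\geq1$, let $\E(\Lambda)$ be the set of measurable symmetric matrix fields with $\Lambda^{-1}I\leq\gamma\leq\Lambda I$. Matrices are measured in the operator norm. Solutions are weak solutions in $H^1_{\rm loc}$, and an \emph{entire solution} is a solution of $L_\gamma u=0$ in $\R^n$. The letter $\beta$ denotes a multi-index. Unless stated otherwise, constants $C$ and $C_\beta$ depend only on $n$ and $\beta$.

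For $\gamma\in\E(\Lambda)$, let $Gh$ be the unique solution of $L_\gamma Gh=h$ with $\nabla Gh\in L^2$ and $Gh\in L^{2n/(n-2)}$. It exists when $h\in L^{2n/(n+2)}$ or $h$ is the divergence of an $L^2$ field, and $G$ is bounded from $L^{2n/(n+2)}$ to $L^{2n/(n-2)}$.

The dipole of moment $p\in\R^n$ is $P_p(x)=p\cdot x/|x|^n$, and $P=P_{e_1}$. Since $|\nabla P_p|\geq|p|\,|x|^{-n}$, it has no critical points when $p\neq0$.

We use the flat torus $\T=(\R/2\pi\Z)\times(\R/\pi\Z)^{n-2}$ and coordinates $(\theta,z)$ on $\T\times\R$. The frequencies of $\T$ of length one are $\pm e_1$. All other nonzero frequencies have length at least two.

\subsection{Hypotheses}
We assume that $n\geq3$. The function $\omega:[0,\infty)\to[0,\infty)$ is continuous, concave and nondecreasing, with $\omega(0)=0$, $\omega(1)=1$ and
\begin{equation}\label{eq:osgood}
\int_0^1\frac{dt}{\omega(t)}<\infty .
\end{equation}
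In particular $\omega(t)\geq\min(t,1)$. We say that $\gamma$ \emph{has modulus} $\omega$ if $|\gamma(x)-\gamma(y)|\leq K\omega(|x-y|)$ for some constant $K$ and all $x,y$. An example is $\omega(t)=\frac t4\log^2(e^2/t)$ for $t\leq1$, extended by $1$. A field with this modulus is H\"older continuous of every order less than one.

\subsection{Main Results}
The first theorem reduces every source to a dipole.

\begin{theorem}\label{thm:tail}
Let $\gamma$ be symmetric, uniformly elliptic and equal to $I$ outside $B_{R}$. Let $\varphi$ be a source supported in $B_R$ and let $j\geq1$. There are a smooth symmetric matrix field $H$ with compact support in $\{|x|>R\}$ and $|H|_{C^j}\leq1/2$, a vector $p\in\R^n$, and $v\in H^1_{\rm loc}(\R^n)$ such that
\[
L_{\gamma+H}v=\varphi\ \textnormal{ in }\R^n,\qquad v=P_p\ \textnormal{ outside some ball.}
\]
\end{theorem}

The shell that removes the dipole is described next.

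\begin{Def}
Let $\Lambda\geq2$, $\rho>1$ and $c_0\in\R$. An \emph{absorber} is a triple $(\Gamma,V,f)$, with $\Gamma\in\E(\Lambda)$, $V\in C^1(\R^n\setminus\{0\})$ and $f$ bounded, such that $\Gamma-I$ and $f$ have compact support in $\{1<|x|<\rho\}$ and
\[
\begin{cases}
L_\Gamma V=f&\textnormal{ in }\R^n\setminus\{0\}\\
V=P+c_0&\textnormal{ for }0<|x|\leq1\\
V=0&\textnormal{ for }|x|\geq\rho .
\end{cases}
\]
\end{Def}

\begin{theorem}\label{thm:absorber}
There are constants $\Lambda,\rho,c_0$, depending only on $n$, for which the following absorbers exist:
\begin{enumerate}
\item[(a)] for each $\omega$, one with $f=0$ and $\Gamma$ of modulus $\omega$;
\item[(b)] for each integer $m\geq1$, one with $\Gamma$ smooth, $|\partial^\beta\Gamma|\leq C_\beta m^{|\beta|}$ and $|f|\leq C2^m\exp(-2^m)$.
\end{enumerate}
\end{theorem}

With this value of $\Lambda$, the two kinds of absorbers give our two main results.

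\begin{theorem}\label{thm:none}
For each $\omega$ satisfying \eqref{eq:osgood}, there is $\gamma\in\E(\Lambda)$ of modulus $\omega$ on $\R^n$ such that every entire solution of $L_\gamma u=0$ is constant.
\end{theorem}

\begin{theorem}\label{thm:double}
There are $c>0$ and a smooth $\gamma\in\E(\Lambda)$, with all derivatives bounded on $\R^n$, such that every nonconstant entire solution of $L_\gamma u=0$ satisfies
\[
\sup_{B_r}|u|\geq\exp(e^{cr})\quad\textnormal{for a sequence of radii }r\to\infty .
\]
\end{theorem}

In particular, the equation of Theorem \ref{thm:double} has no nonconstant solution of polynomial or exponential growth.

\section{Some Remarks on the Construction and its Optimality}\label{sec:optimal}

A first attempt would be to damp the solutions with concentric layers of high and low conductivity. This cannot succeed. Let $\gamma=\sigma(r)I\in\E(\Lambda)$, with $r=|x|$ and $\sigma=1$ near the origin. There is an entire solution $u=h(r)x_1/r$ with $h=r$ near the origin. The function $y=r\sigma h'/h$ starts from the value $1$ and satisfies
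\[
ry'=(n-1)\sigma-(n-2)y-y^2/\sigma .
\]
The right-hand side is positive for $y=0$ and nonpositive for $y\geq\Lambda$. Hence $0\leq y\leq\Lambda$ and $|u|=O(r^{\Lambda^2})$. The coefficient must therefore move the field to higher angular frequencies. How fast it can do so is limited by its regularity, and the next result shows that Theorem \ref{thm:double} attains the limit.

\begin{theorem}\label{thm:optimal}
Let $\gamma\in\E(\Lambda')$ be Lipschitz on $\R^n$ with constant at most $\Lambda'$. There is $C=C(n,\Lambda')$ such that the entire solutions with $\sup_{B_r}|u|=O(\exp(e^{Cr}))$ form a space of infinite dimension.
\end{theorem}

\begin{proof}
Constants in this proof may depend on $\Lambda'$. We use the three-spheres inequality \cite[Thm. 1.10]{ARRV}: there are $C$ and $\vartheta\in(0,1)$, depending only on $n$ and $\Lambda'$, such that every solution $w$ in a ball $B(y,4)$ satisfies
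\begin{equation}\label{eq:three}
|w|_{L^2(B(y,2))}\leq C\,|w|_{L^2(B(y,1))}^{\vartheta}\,|w|_{L^2(B(y,3))}^{1-\vartheta}.
\end{equation}
Let $M(x)=\exp(\vartheta^{-2|x|})$. Let $\varphi\in L^2(B_1)$, extended by zero, be such that $\int U\varphi\neq0$ for some solution $U$ in $B_2$.

\emph{Step 1. There is $d>0$ such that $|M(L_\gamma w-\varphi)|_{L^2}\geq d$ for every compactly supported $w\in H^1(\R^n)$ with $L_\gamma w\in L^2$.}

Suppose not. Then for each $\eta\in(0,1]$ there is such a $w$ with $L_\gamma w=\varphi+f$ and $|Mf|_{L^2}\leq\eta$. By uniqueness, $w=G(\varphi+f)$. For integers $k\geq4$, let $f_k$ be the restriction of $f$ to $\{|x|>k-3\}$. The mapping property of $G$ and H\"older's inequality give
\[
\sup_y|Gf_k|_{L^2(B(y,3))}\leq C\eta\,|M^{-1}|_{L^n(|x|>k-3)}\leq C\eta\exp(-\tfrac12\vartheta^{6-2k}).
\]
Fix $\tau\geq1$ and set $\epsilon_k=\exp(-\tau\vartheta^{-k})$. If $\eta$ is small enough in terms of $\tau$, the last quantity is at most $\epsilon_{k+1}$ for all $k\geq4$.

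Let $a_k=\sup_{|x|\geq k}|w|_{L^2(B(x,1))}$. The function $w-Gf_k=G(\varphi+f-f_k)$ is a solution in $\{|x|>k-3\}$. Its $L^2$ norm on balls of radius $3$ is bounded independently of $k$, $\eta$ and $\tau$. Given $|x|\geq k$, we apply \eqref{eq:three} to this function at $y=x+x/|x|$. Since $B(x,1)\subset B(y,2)$ and $|y|\geq k+1$, we obtain
\[
a_k\leq C_1(a_{k+1}+\epsilon_{k+1})^\vartheta+\epsilon_{k+1},
\]
where $C_1$ depends on $\varphi$ but not on $k$, $\eta$ or $\tau$. Choose $K$ with $C_1(K+1)^\vartheta+1\leq K$. As $\epsilon_{k+1}^\vartheta=\epsilon_k$, the bound $a_{k+1}\leq K\epsilon_{k+1}$ implies $a_k\leq K\epsilon_k$. Since $a_k=0$ for large $k$, we conclude that $a_4\leq K\epsilon_4$. Thus
\[
|G\varphi|_{L^2(B(x,1))}\leq K\epsilon_4+C\eta\qquad\textnormal{for }|x|\geq4 .
\]
Letting $\eta\to0$ and then $\tau\to\infty$ shows that $G\varphi=0$ for $|x|>3$. By unique continuation, $G\varphi=0$ for $|x|>1$. The computation leading to \eqref{eq:dual} then gives $\int U\varphi=0$, a contradiction.

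\emph{Step 2. There is an entire solution $u$ with $u/M\in L^2$ and $\int u\varphi\neq0$.}

For $R>1$, let $\mathcal S_R$ be the space of solutions in $H^1(B_R)$. Let $h\in L^2(B_R)$ be orthogonal to $\mathcal S_R$, and let $w\in H^1_0(B_R)$ solve $L_\gamma w=h$. The restriction to $B_R$ of any $\zeta\in C_0^\infty(\R^n)$ is the sum of an element of $\mathcal S_R$ and some $\zeta_0\in H^1_0(B_R)$. Therefore
\[
-\int\gamma\nabla w\cdot\nabla\zeta=-\int\gamma\nabla w\cdot\nabla\zeta_0=\int h\zeta_0=\int h\zeta .
\]
So $L_\gamma w=h$ holds in $\R^n$ when both functions are extended by zero.

By Step 1, the distance in $L^2(B_R)$ from $M\varphi$ to $M\mathcal S_R^\perp=(M^{-1}\mathcal S_R)^\perp$ is at least $d$. Hence there is $u_R\in\mathcal S_R$ with $|u_R/M|_{L^2(B_R)}\leq1$ and $\int u_R\varphi\geq d/2$. By Caccioppoli's inequality, a subsequence converges weakly in $H^1_{\rm loc}$ as $R\to\infty$. The limit is the required solution.

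\emph{Conclusion.} By Step 2, the $L^2(B_1)$ closure of the entire solutions with $u/M\in L^2$ contains the restriction of every solution in $B_2$. These restrictions form a space of infinite dimension, by solvability of the Dirichlet problem and unique continuation. Finally, the local boundedness estimate for solutions turns $u/M\in L^2$ into $\sup_{B_r}|u|=O(\exp(\vartheta^{-2r-2}))$.
\end{proof}

\begin{remark}\rm
Suppose only that $L_\gamma$ has the weak unique continuation property. If the function $h$ of Step 2 is supported in $B_r$, then $w$ vanishes outside $B_r$, so $h$ is orthogonal to $\mathcal S_{r+1}$. Solutions in $B_{r+1}$ are thus limits in $L^2(B_r)$ of solutions in any larger ball, and a telescoping series yields nonconstant entire solutions. This is the argument of \cite{Lax,Mal}. By \cite{Jez}, it applies to log-Lipschitz coefficients, whereas Theorem \ref{thm:none} allows moduli of order $t\log^{1+\epsilon}(1/t)$. It also applies to scalar H\"older coefficients of order greater than $2/3$ \cite{Jez}, and even of order $1/2$ \cite{Half}. Anisotropy is therefore needed in Theorem \ref{thm:none} at this regularity.
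\end{remark}

\section{Proofs and Auxiliary Results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:tail}}
Errors will be absorbed in the coefficient by means of the symmetric matrix
\[
Q(\xi,E)=\frac{E\otimes\xi+\xi\otimes E}{|\xi|^2}-\frac{(E\cdot\xi)\,\xi\otimes\xi}{|\xi|^4},\qquad \xi\neq0 .
\]
It is linear in $E$, unchanged when $\xi$ and $E$ are multiplied by the same number, and satisfies $Q(\xi,E)\xi=E$. Hence, if $v$ and the vector field $E$ are smooth and $\nabla v\neq0$ on the support of $E$, then
\begin{equation}\label{eq:Q}
L_{I+Q(\nabla v,E)}\,v=\Delta v+\nabla\cdot E .
\end{equation}

\begin{lemma}\label{lem:cut}
Let $\Omega$ be either $\{1\leq|x|\leq2\}$, with $t=|x|$, or $\T\times[0,1]$, with $t=z$. Let $\chi$ be a smooth function of $t$ that is constant near each boundary component. Let $v$ be smooth, harmonic and without critical points in $\Omega$. Let $w_i$ be harmonic, with zero mean on each level set of $t$, and let $w_i\to0$ in $C^\infty(\Omega)$. For large $i$, there are smooth symmetric $H_i$, compactly supported in the interior of $\Omega$, such that $H_i\to0$ in $C^\infty(\Omega)$ and $L_{I+H_i}(v+\chi w_i)=0$.
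\end{lemma}

\begin{proof}
The function $h_i=\Delta(\chi w_i)=2\chi'\partial_tw_i+w_i\Delta\chi$ vanishes near $\partial\Omega$ and has zero mean on each level set $\Sigma$ of $t$. On each $\Sigma$, let $q_i$ be the solution of $\Delta_\Sigma q_i=-h_i$ with zero mean, and let $E_i=\nabla_\Sigma q_i$. Then $\nabla\cdot E_i=-h_i$, the fields $E_i$ vanish near $\partial\Omega$, and $E_i\to0$ in $C^\infty(\Omega)$. For large $i$, the function $v+\chi w_i$ has no critical points. We take $H_i=Q(\nabla(v+\chi w_i),E_i)$ and use \eqref{eq:Q}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:tail}}]
For any source $\psi$, the function $G\psi$ is harmonic near infinity, decays, and has zero flux. Its expansion in spherical harmonics therefore has no radial term and reads
\[
G\psi=P_{p(\psi)}+O(|x|^{-n}),
\]
with $p(\psi)$ linear in $\psi$ and with corresponding bounds on derivatives. Let $U=x_1-G\big(\nabla\cdot((\gamma-I)e_1)\big)$. This is an entire solution with $U=x_1+O(|x|^{2-n})$ and $\nabla U=e_1+O(|x|^{1-n})$. Green's formula gives
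\begin{equation}\label{eq:moment}
\int U\psi=\lim_{r\to\infty}\int_{\partial B_r}(U\partial_rG\psi-G\psi\,\partial_rU)=-|S^{n-1}|\,p_1(\psi).
\end{equation}

If $G\varphi$ vanishes for $|x|>R$, we take $H=0$, $v=G\varphi$ and $p=0$. Otherwise $G\varphi$ is analytic and nonconstant in $\{|x|>R\}$. This set then contains a closed ball $D$ on which $\nabla G\varphi\neq0$ and $\partial_1U>0$. Let $\zeta\geq0$ be a nonzero smooth function supported in $D$, and let $\psi=\partial_1\zeta$. By \eqref{eq:moment}, $p(\psi)\neq0$.

Set $v_s=G\varphi+sG\psi$. For small $s$, we have $\nabla v_s\neq0$ on $D$. The field $H'=Q(\nabla v_s,-s\zeta e_1)$ then satisfies
\[
L_{\gamma+H'}v_s=\varphi+s\psi-s\,\partial_1\zeta=\varphi .
\]
We fix $s$ so that $|H'|_{C^j}\leq1/2$ and $p:=p(\varphi)+sp(\psi)\neq0$.

As $r\to\infty$, the harmonic functions $r^{n-1}v_s(rx)-P_p(x)$ tend to zero in $C^\infty(\{1\leq|x|\leq2\})$. They have zero mean on spheres. We apply Lemma \ref{lem:cut} with $\chi=1$ near the inner sphere and $\chi=0$ near the outer sphere, and scale back. For large $r$, this gives a function $v$ equal to $v_s$ in $B_r$ and to $P_p$ outside $B_{2r}$. It solves $L_{\gamma+H'+H''}v=\varphi$, where $H''$ is supported in $\{r<|x|<2r\}$, away from $D$, and $|H''|_{C^j}\leq1/2$. We take $H=H'+H''$.
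\end{proof}

\subsection{Proof of Theorem \ref{thm:absorber}}
We first work on the cylinder. The following lemma is a version of the basic step in \cite{KLP,Man,Miller,Plis}.

\begin{lemma}\label{lem:step}
There is $S_0\geq2$, depending only on $n$, with the following property. Let $\{i,i'\}=\{1,2\}$. Let $k<k'\leq2k$ be positive integers such that $\cos k\theta_i$ and $\cos k'\theta_{i'}$ are defined on $\T$. Let $\delta>0$, set
\[
\epsilon=(k'-k)/k,\qquad S=(k'-k)\delta,
\]
and assume that $S\geq S_0$. Then there are a smooth symmetric $A$ and a smooth $v$ on $\T\times[0,\delta]$, with $L_Av=0$, such that:
\begin{enumerate}
\item[(i)] $A=I$ near $z=0$ and $z=\delta$, $\frac12I\leq A\leq101\,I$, and
\[
|\partial^\beta(A-I)|\leq C_\beta\big(\epsilon\delta^{-|\beta|}+k^{|\beta|}e^{-S}\big);
\]
\item[(ii)] $v=e^{-kz}\cos k\theta_i$ near $z=0$, $v=e^{-S-k'z}\cos k'\theta_{i'}$ near $z=\delta$, and $|v|+|\nabla v|\leq Ck$.
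\end{enumerate}
\end{lemma}

\begin{proof}
Note that $k\delta\geq S\geq S_0$. Fix $b\in C_0^\infty((\frac14,\frac34))$ with $0\leq b\leq3$ and $\int b=1$. Let
\[
y_1(z)=\exp\Big(-kz-3S\int_0^{z/\delta}b\Big),\qquad y_2(z)=e^{-S-k'z}.
\]
Since $\log(y_2/y_1)=S\big(-1-z/\delta+3\int_0^{z/\delta}b\big)$, we have
\begin{equation}\label{eq:ratio}
y_2\leq e^{-S}y_1\ \textnormal{ on }[0,\tfrac\delta4],\qquad y_1\leq e^{-S}y_2\ \textnormal{ on }[\tfrac{3\delta}4,\delta].
\end{equation}

For $\delta/4\leq z\leq3\delta/4$, we take $v=y_1\cos k\theta_i+y_2\cos k'\theta_{i'}$ and $A=I+(a-1)e_i\otimes e_i$, where
\[
a=\frac{y_1''}{k^2y_1}=\big(1+3\epsilon b(z/\delta)\big)^2-\frac{3\epsilon}{k\delta}\,b'(z/\delta).
\]
Then $L_Av=0$ and $|\partial^\beta(a-1)|\leq C_\beta\epsilon\delta^{-|\beta|}$. Also $\frac12\leq a\leq101$ if $S_0$ is large, and $a=1$ near both ends of this interval.

For $0\leq z\leq\delta/4$, we have $y_1=e^{-kz}$. Let $\chi$ be a fixed cutoff evaluated at $z/\delta$, equal to $0$ near $z=0$ and to $1$ near $z=\delta/4$. We take $v=y_1\cos k\theta_i+\chi y_2\cos k'\theta_{i'}$. Then $\Delta v+\nabla\cdot E=0$ with
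\[
E=-(\chi''y_2+2\chi'y_2')\,\frac{\sin k'\theta_{i'}}{k'}\,e_{i'} .
\]
The gradient of the first term of $v$ has length $ky_1$. By \eqref{eq:ratio} and $1/\delta\leq k$, the fields $\xi=\nabla v/(ky_1)$ and $\tilde E=E/(ky_1)$ satisfy
\[
|\xi|\geq1-Ce^{-S},\qquad|\partial^\beta\xi|\leq C_\beta k^{|\beta|},\qquad|\partial^\beta\tilde E|\leq C_\beta k^{|\beta|}e^{-S}.
\]
For $S_0$ large, $A=I+Q(\xi,\tilde E)$ thus obeys the bounds in (i), and $L_Av=0$ by \eqref{eq:Q}. Moreover $A=I$ near $z=0$ and $z=\delta/4$.

For $3\delta/4\leq z\leq\delta$, we have $y_1=e^{-3S-kz}$, so both modes are again harmonic. We remove the first one in the same way, exchanging the roles of the two modes and using the second half of \eqref{eq:ratio}.

The three pieces agree near their common boundaries. The bound in (ii) follows from $y_1,y_2\leq1$ and $|y_1'|,|y_2'|\leq10k$.
\end{proof}

We use twice the following observation. If each of a family of functions has modulus $\omega$ with constant $K$, and at most one of them is nonzero at any point, then their sum has modulus $\omega$ with constant $2K$. Indeed, at most two terms contribute to a given increment.

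\begin{lemma}\label{lem:cylinder}
Let $\ell=2S_0+3$. On $\T\times\R$ there are $A\in\E(101)$, $v\in C^1$ and $f$ such that $L_Av=f$, the functions $A-I$ and $f$ vanish outside $\T\times(0,\ell)$, and
\[
v=e^{-z}\cos\theta_1\ \textnormal{ for }z\leq0,\qquad v=0\ \textnormal{ for }z\geq\ell .
\]
They can be chosen in either of two ways:
\begin{enumerate}
\item[(a)] given $\omega$, with $f=0$ and $A$ of modulus $\omega$;
\item[(b)] given $m\geq1$, with $A$ smooth, $|\partial^\beta A|\leq C_\beta m^{|\beta|}$ and $|f|\leq C2^m\exp(-2^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We stack layers from Lemma \ref{lem:step}, starting at $z=0$ with $k=1$ and $i=1$, and alternating between $\theta_1$ and $\theta_2$. All frequencies after the first will be even, so the modes are defined on $\T$. Each solution is multiplied by the constant that makes it continue the previous one. Across a layer, the frequency at most doubles and the amplitude is multiplied by $e^{-S-k'\delta}\leq e^{-2}$. By (ii), we thus have $|v|+|\nabla v|\leq C2^{-l}$ on the $l$-th layer.

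(a) Let $t_j=2^{-j/4}$. Since $\omega$ is nondecreasing, $t_j/\omega(t_j)\leq C\int_{t_{j+1}}^{t_j}dt/\omega(t)$. By \eqref{eq:osgood}, we can choose $j_0\geq2$ such that $\sum_{j\geq j_0}2t_j/\omega(t_j)\leq1$ and
\begin{equation}\label{eq:j0}
2^{j/2-1}\geq S_0,\qquad2^{j+1}\exp(-2^{j/2-1})\leq t_j\qquad\textnormal{for }j\geq j_0 .
\end{equation}
For $0\leq j<j_0$, we pass from frequency $2^j$ to $2^{j+1}$ in one layer of thickness $S_02^{-j}$. For $j\geq j_0$, let $N_j$ be the power of two in $[1/\omega(t_j),2/\omega(t_j))$. We pass from $2^j$ to $2^{j+1}$ in $N_j$ layers, each with $\delta=t_j$ and $k'-k=2^j/N_j$. As $N_j<2/t_j$, this increment is an even integer, and
\[
S\geq2^jt_j^2/2=2^{j/2-1},\qquad\epsilon\leq1/N_j\leq\omega(t_j).
\]
By \eqref{eq:j0} and (i), on such a layer $|A-I|\leq C\omega(t_j)$ and $|\nabla A|\leq C\omega(t_j)/t_j$. Extend $A-I$ by zero outside the layer. Its increment between two points at distance $s$ is at most $C\omega(t_j)\min(1,s/t_j)\leq C\omega(s)$, by concavity. The finitely many layers with $j<j_0$ are smooth. By the observation above, $A$ has modulus $\omega$.

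The total thickness is $z_\infty\leq2S_0+\sum_{j\geq j_0}N_jt_j\leq2S_0+1$. For $z\geq z_\infty$ we have $A=I$, and we set $v=0$. Since $v$ and $\nabla v$ tend to zero uniformly as $z\uparrow z_\infty$, the function $v$ is $C^1$ and is a weak solution across $z=z_\infty$.

(b) For $0\leq j<m$, we pass from $k=2^j$ to $2k$ in one layer of thickness $\delta=S_02^{-j}+1/m$. Then $\epsilon=1$, $\delta^{-1}\leq m$ and $S=S_0+k/m$. Since $k^{|\beta|}e^{-k/m}\leq C_\beta m^{|\beta|}$, (i) gives the bounds on $A$. The layers end at some $z_m\leq\ell-2$. Beyond $z_m$, we continue with $A=I$ and the last mode, which has frequency $2^m$ and amplitude at most $\exp(-2^m(z-z_m))$. We multiply it by a fixed cutoff in $z$, equal to $1$ for $z\leq\ell-1$ and to $0$ for $z\geq\ell$. The resulting error $f$ is at most $C2^m\exp(-2^m)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:absorber}}]
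We connect the dipole to the first mode of the cylinder. Steps 1 to 3 do not depend on $\omega$ or $m$.

\emph{Step 1. A manifold with a cylindrical end.}
There is a bounded domain $X\subset\R^n$ whose boundary is diffeomorphic to $\T$. Indeed, a torus embedded as a hypersurface in an open half-space of $\R^d$ generates by rotation a torus of one more dimension in $\R^{d+1}$. Using a collar of $\partial X$, attach $\T\times[0,\infty)$ to $X$ and call the resulting manifold $N$. Give $N$ a smooth metric $g$ that is the flat product on $\T\times[0,\infty)$ and is Euclidean on some ball $D\subset X$.

Let $h\in C_0^\infty(N)$ have zero integral. By Poincar\'e's inequality on a connected compact piece of $N$ and the Riesz theorem, there is $W_h$ with $\Delta_gW_h=h$ and finite Dirichlet integral. On the end, beyond the support of $h$, finite energy leaves only a constant and decaying Fourier modes. We normalize the constant to be zero.

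\emph{Step 2. A dipole that excites the first mode.}
Let $\chi(z)$ be a cutoff equal to $0$ on $X$ and to $1$ for $z\geq1$. The function $h=\Delta_g(\chi e^z\cos\theta_1)$ has compact support and zero integral. Hence $U=\chi e^z\cos\theta_1-W_h$ is harmonic on $N$, and $U=e^z\cos\theta_1+O(e^{-z})$. By unique continuation \cite{AKS}, $U$ is not constant on $D$. After a rigid motion of $\R^n$, we may assume that $0\in D$ and $\partial_1U(0)\neq0$.

Let $\chi_0$ be a radial cutoff supported in $D$ and equal to $1$ near $0$. Let $h_0$ be the Laplacian of $\chi_0P$ away from $0$. It extends smoothly by zero at the origin and is odd in $x_1$. So $V_0=\chi_0P-W_{h_0}$ is harmonic on $N\setminus\{0\}$, and on the end
\[
V_0=e^{-z}(a\cos\theta_1+a'\sin\theta_1)+O(e^{-2z}).
\]
We pair the dipole field with $U$ to read off $\nabla U(0)$, as is done for the adjoint problem in \cite{BC}. The flux of $U\nabla V_0-V_0\nabla U$ is the same through a small sphere $\partial B_r$ and through $\T\times\{z\}$. The first tends to $-|S^{n-1}|\,\partial_1U(0)$ as $r\to0$, and the second tends to $-a|\T|$ as $z\to\infty$. Hence $a\neq0$. After a translation in $\theta_1$,
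\[
V_0=a_0e^{-z}\cos\theta_1+O(e^{-2z}),\qquad a_0>0 .
\]

\emph{Step 3. Removing the remainders.}
The function $e^{-z}\cos\theta_1$ has no critical points. As $L\to\infty$, the harmonic functions $a_0^{-1}e^LV_0(\theta,z+L)-e^{-z}\cos\theta_1$ tend to zero in $C^\infty(\T\times[0,1])$, and they have zero mean on each torus. By Lemma \ref{lem:cut}, a small smooth change of the coefficient in $\T\times(L,L+1)$, for one large $L$, lets us replace $V_0$ by $a_0e^{-z}\cos\theta_1$ for $z\geq L+1$.

Near the origin, $V_0=P+c+w$, where $c$ is a constant and $w$ is harmonic with $w(0)=0$. The functions $r^{n-1}w(rx)$ have zero mean on spheres and tend to zero in $C^\infty(\{1\leq|x|\leq2\})$ as $r\to0$. By Lemma \ref{lem:cut} again, a small smooth change of the coefficient in $\{r<|x|<2r\}$, for one small $r$, lets us replace $V_0$ by $P+c$ in $B_r$.

\emph{Step 4. Return to $\R^n$.}
For $z\geq L+1$, we now use the coefficient and the function of Lemma \ref{lem:cylinder}, translated by $L+1$, with the function multiplied by $a_0e^{-L-1}$. The resulting function vanishes for $z\geq L':=L+1+\ell$.

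Let $\Psi$ be a fixed diffeomorphism from the compact part $\{z\leq L'+2\}$ of $N$ onto the union of $X$ and a closed outer collar of $\partial X$ in $\R^n$, equal to the identity on $X$. In local coordinates, the coefficient associated with $g$ is $\sqrt{\det g}\,g^{-1}$. Under $\Psi$, a coefficient $A$ and a right-hand side $f$ become
\[
\frac{D\Psi\,A\,D\Psi^T}{|\det D\Psi|}\circ\Psi^{-1}\qquad\textnormal{and}\qquad\frac f{|\det D\Psi|}\circ\Psi^{-1}.
\]
On the image of $\{L'\leq z\leq L'+1\}$, where the function vanishes, we join the coefficient to $I$ by a fixed smooth convex combination. We extend the coefficient by $I$ and the function by $0$ to the rest of $\R^n$. Finally, we replace $x$ by $rx$ and multiply the function by $r^{n-1}$.

The result is an absorber with $c_0=r^{n-1}c$. All these operations are smooth and independent of $\omega$ and $m$. So $\Lambda$, $\rho$ and $c_0$ depend only on $n$, and properties (a) and (b) of Lemma \ref{lem:cylinder} are inherited, with new constants.
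\end{proof}

\subsection{Proof of Theorems \ref{thm:none} and \ref{thm:double}}\label{sec:induction}
Take a countable subset of $C_0^\infty(\R^n)$ that is $C^1$-dense in $C_0^\infty(B_k)$ for every $k$. Let $(\varphi_j)_{j\geq1}$ list the first partial derivatives of its elements, each one infinitely often. These are sources, and a locally integrable function orthogonal to all of them is constant.

We define coefficients $\gamma_j$ and radii $R_j$ such that $\gamma_j=I$ outside $B_{R_j}$ and $\varphi_j$ is supported in $B_{R_j}$. We start from $\gamma_1=I$. Given $\gamma_j$, Theorem \ref{thm:tail} applied to $\varphi_j$ with the index $j$ provides $H_j$, $p$ and $v$. Choose an integer $m=m_j>R_j$ such that $H_j=0$ and $v=P_p$ outside $B_{m/2}$, and an orthogonal matrix $O$ with $p=|p|Oe_1$. Let $(\Gamma,V,f)$ be an absorber, and set
\[
K_j(x)=O\,\Gamma(O^Tx/m)\,O^T-I,\qquad\gamma_{j+1}=\gamma_j+H_j+K_j,
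\]
\[
w_j(x)=\begin{cases}v(x)+|p|\,m^{1-n}c_0&\textnormal{ for }|x|\leq m\\ |p|\,m^{1-n}V(O^Tx/m)&\textnormal{ for }|x|\geq m .\end{cases}
\]
The two expressions for $w_j$ agree for $m/2<|x|\leq m$. Hence $w_j\in H^1(\R^n)$ vanishes outside $B_{\rho m}$ and
\begin{equation}\label{eq:wj}
L_{\gamma_{j+1}}w_j=\varphi_j+f_j,\qquad f_j(x)=|p|\,m^{-1-n}f(O^Tx/m).
\end{equation}
We choose $R_{j+1}>\rho m$ such that $\varphi_{j+1}$ is supported in $B_{R_{j+1}}$.

Let $\gamma=I+\sum_j(H_j+K_j)$. The terms have disjoint supports and the sum is locally finite, so $\gamma\in\E(\Lambda)$. Since $\gamma=\gamma_{j+1}$ near the support of $w_j$, equation \eqref{eq:wj} holds with $\gamma$ in place of $\gamma_{j+1}$. By \eqref{eq:dual}, every entire solution of $L_\gamma u=0$ satisfies
\begin{equation}\label{eq:final}
\Big|\int u\varphi_j\Big|\leq|f_j|_{L^1}\sup_{B_{\rho m_j}}|u|\qquad\textnormal{for all }j .
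\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{thm:none}}]
We use at every stage the same absorber, given by Theorem \ref{thm:absorber}(a). As $m_j\geq1$, the fields $K_j$ have modulus $\omega$ with a common constant. So do the $H_j$, since $|H_j|_{C^1}\leq1/2$ and $\omega(t)\geq\min(t,1)$. Hence $\gamma$ has modulus $\omega$. All the $f_j$ vanish, so by \eqref{eq:final} every entire solution is orthogonal to every $\varphi_j$, and is constant.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:double}}]
At stage $j$, we use the absorber of Theorem \ref{thm:absorber}(b) whose parameter is the radius $m=m_j$. Then $|\partial^\beta K_j|\leq C_\beta$ for all $j$. Also $|\partial^\beta H_j|\leq1/2$ for all $j\geq|\beta|$, and each of the finitely many other $H_j$ is smooth with compact support. Hence all derivatives of $\gamma$ are bounded.

The vector $p$ is fixed before $m$ is chosen. We may therefore take $m_j$ so large that
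\[
|f_j|_{L^1}\leq C|p|\,m_j^{-1}2^{m_j}\exp(-2^{m_j})\leq\exp(-2^{m_j-1}).
\]
Let $u$ be a nonconstant entire solution. Some source $\varphi$ in our list has $\kappa=|\int u\varphi|>0$, and $\varphi=\varphi_j$ for infinitely many $j$. For these $j$ and $r=\rho m_j$, inequality \eqref{eq:final} gives $\sup_{B_r}|u|\geq\kappa\exp(2^{r/\rho-1})$. This proves the theorem with any $c<(\log2)/\rho$.
\end{proof}

\section{Extensions}\label{sec:ext}

We adapt the construction to scalar coefficients, and then translate the results to Riemannian metrics.

\subsection{Scalar Coefficients.}
A smooth coefficient always admits nonconstant entire solutions. If its derivatives are not bounded, however, nothing can be said about their growth, even in the isotropic case.

\begin{theorem}\label{thm:scalar}
There is $\Lambda'=\Lambda'(n)$ with the following property. For every nondecreasing $M:[0,\infty)\to[1,\infty)$, there is a smooth function $\sigma$ on $\R^n$, with $1/\Lambda'\leq\sigma\leq\Lambda'$, such that every entire solution of $\nabla\cdot(\sigma\nabla u)=0$ with $|u(x)|=O(M(|x|))$ is constant.
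\end{theorem}

A sequence of coefficients $G$-converges on a bounded open set if, for each right-hand side, the solutions of the Dirichlet problem converge weakly in $H^1_0$. On each class $\E(\Lambda')$, this convergence is compact and metrizable, it passes to open subsets, and it is implied by convergence almost everywhere \cite[Ch. 1]{All}. We also use the theorem of Marino and Spagnolo \cite{MSp}: there is $\Lambda'\geq\Lambda$, depending only on $n$ and $\Lambda$, such that every element of $\E(\Lambda)$ is a $G$-limit of scalar coefficients in $\E(\Lambda')$.

\begin{proof}
We modify the induction of Section \ref{sec:induction}. Suppose that $\sigma_j$ is smooth, lies between $1/\Lambda'$ and $\Lambda'$, and equals $1$ outside $B_{R_j}$. Perform one stage for $\gamma_j=\sigma_jI$, with an absorber for which $f=0$. This gives $\gamma'$, $w_j$ and $R>R_j$ such that $L_{\gamma'}w_j=\varphi_j$. Here $\gamma'=\sigma_jI$ in $B_{R_j}$, $\gamma'\in\E(\Lambda)$ in the shell $Y=\{R_j<|x|<R\}$, and $\gamma'=I$ and $w_j=0$ outside $B_R$.

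On $Y$, the field $\gamma'$ is a $G$-limit of scalar coefficients $\sigma^i\in\E(\Lambda')$. By approximation almost everywhere and metrizability, we may take them smooth and equal to $1$ near $\partial Y$. Extend them by $\sigma_j$ inside and by $1$ outside. By compactness and locality, they $G$-converge to $\gamma'$ on $B_{R+3}$.

The solutions $w^i\in H^1_0(B_{R+3})$ of $\nabla\cdot(\sigma^i\nabla w^i)=\varphi_j$ therefore converge to $w_j$ in $L^2$. They are harmonic for $R<|x|<R+3$, so they tend to zero in $C^1$ on $\{R+1\leq|x|\leq R+2\}$. We cut them off in this region. For large $i$, we obtain a compactly supported solution for the coefficient $\sigma_{j+1}:=\sigma^i$ with right-hand side $\varphi_j+f_j$, where $f_j$ is supported in $\overline{B}_{R+2}$ and
\[
|f_j|_{L^1}\,M(R+2)\leq1/j .
\]
We continue with $R_{j+1}\geq R+3$ and let $\sigma=\lim\sigma_j$.

If $u$ is an entire solution with $|u(x)|\leq KM(|x|)$, then \eqref{eq:dual} gives $|\int u\varphi_j|\leq K/j$. Each source in the list occurs infinitely often, so $u$ is orthogonal to all of them and is constant.
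\end{proof}

\subsection{Riemannian Metrics.}
The metric $g=(\det\gamma)^{1/(n-2)}\gamma^{-1}$ satisfies $\sqrt{\det g}\,g^{-1}=\gamma$. Its harmonic functions are thus the solutions of $L_\gamma u=0$, and Theorems \ref{thm:none} and \ref{thm:double} take the following form.

\begin{corollary}
For $n\geq3$, there are complete metrics $g_1$ and $g_2$ on $\R^n$, both bi-Lipschitz to the Euclidean metric, such that:
\begin{enumerate}
\item[(a)] $g_1$ is H\"older continuous of every order less than one and has no nonconstant harmonic function;
\item[(b)] $g_2$ is smooth, with bounded derivatives of all orders, and every nonconstant harmonic function grows doubly exponentially along a sequence of radii.
\end{enumerate}
\end{corollary}

\begin{remark}\rm
By \cite{GW}, every smooth connected noncompact Riemannian manifold is embedded in a Euclidean space by harmonic functions. Part (a) shows that this fails completely for H\"older metrics. By \cite{CM97}, harmonic functions of a given polynomial growth form a finite dimensional space for every metric bi-Lipschitz to the Euclidean one. Part (b) shows that the existence of nonconstant ones is not a bi-Lipschitz invariant, even among metrics of bounded geometry.
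\end{remark}

\end{document}
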